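\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\lcm}{lcm}
\allowdisplaybreaks

\title[The converse of Jessen's theorem]{Shifted trapezoidal rules converge for all integrable functions only along finitely many divisibility chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Shifted trapezoidal rules, or Riemann sums, are studied for periodic functions that are merely integrable. Jessen proved in 1934 that they converge for almost every shift if each number of nodes divides the next. Here the converse is established: convergence holds for all integrable functions if and only if the numbers of nodes form finitely many divisibility chains. The corresponding characterization is given for shifted lattice rules in every dimension. When the condition fails, divergence occurs in every Orlicz class whose defining function is of smaller order than $t\ln t/\ln\ln t$. This threshold is shown to be attained, and so is the one in which $\ln t/\ln\ln t$ is raised to any real power $\beta>1$. The divergent integrands are built from bumps placed on trapezoidal grids with a random number of nodes.
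\end{abstract}

\maketitle

\section{Introduction}
We consider numerical integration of periodic functions without any smoothness. Let $\TT^d=\RR^d/\ZZ^d$. For $f\in L^1(\TT^d)$, a finite subgroup $\Lambda\subset\TT^d$ and a shift $x\in\TT^d$, we approximate
\[ I(f)=\int_{\TT^d}f(y)\rd y\qquad\text{by}\qquad R_\Lambda f(x)=\frac1{|\Lambda|}\sum_{y\in\Lambda}f(x+y). \]
This is a shifted lattice rule. For $d=1$ it is the shifted trapezoidal rule
\[ R_nf(x)=\frac1n\sum_{j=0}^{n-1}f\Bigl(x+\frac jn\Bigr). \]

With a uniformly distributed shift \cite{CP1976}, these rules are unbiased for every integrable $f$, as is the plain Monte Carlo method. The Monte Carlo method moreover converges almost surely for every integrable $f$.

Which sequences of shifted rules obey the same strong law? Call a set of positive integers a \emph{chain} if it is totally ordered by divisibility. Jessen \cite{Je1934} proved that $R_nf\to I(f)$ almost everywhere along every infinite chain, for every $f\in L^1(\TT)$. The same then holds along a finite union of chains. It does not hold along all of $\NN$ \cite{MZ1937,Ur1937}, and the problem of deciding for which sets it holds has been studied since; see the survey \cite{RW2006}. We show that there are no further examples.

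To state the result in every dimension we need some notation. The dual lattice of $\Lambda$ is $\Lambda^\perp=\{k\in\ZZ^d\mid k\cdot y\in\ZZ\text{ for all }y\in\Lambda\}$. It has index $|\Lambda|$ in $\ZZ^d$, and the Fourier modes $\phi_k(x)=e^{2\pi ik\cdot x}$ satisfy
\begin{equation}\label{eq:alias}
R_\Lambda\phi_k=\begin{cases}\phi_k&\text{if }k\in\Lambda^\perp,\\ 0&\text{otherwise.}\end{cases}
\end{equation}
Let $\Lcal$ be an infinite family of finite subgroups of $\TT^d$. It has finitely many members of each order, and limits along $\Lcal$ are taken as $|\Lambda|\to\infty$. We call $\Lcal$ \emph{consistent} if each $k\ne0$ lies in $\Lambda^\perp$ for only finitely many $\Lambda\in\Lcal$. By \eqref{eq:alias}, this just means that the rules converge for trigonometric polynomials. For $d=1$ we identify $\Lcal$ with the set $\Ncal\subset\NN$ of its numbers of nodes, and consistency is automatic.

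\begin{definition}\label{def:main}
A family $\Lcal$ is
\begin{enumerate}
\item \emph{good} for a class of functions if $R_\Lambda f\to I(f)$ almost everywhere along $\Lcal$ for every $f$ in the class;
\item \emph{almost nested} if there are finite subgroups $\Gamma_1\subset\Gamma_2\subset\cdots$ of $\TT^d$ and a constant $C$ such that every $\Lambda\in\Lcal$ is a subgroup of index at most $C$ in some $\Gamma_j$;
\item \emph{wide} if for all $m,W\in\NN$ it has members $\Lambda_1,\dots,\Lambda_m$ with
\begin{equation}\label{eq:separated}
[\Lambda_i:\Lambda_i\cap\Lambda_j]>W\qquad\text{for all }i\ne j.
\end{equation}
\end{enumerate}
\end{definition}

Throughout, $\Phi$ denotes a non-decreasing function $[0,\infty)\to[0,\infty)$, and $L_\Phi$ is the class of $f\in L^1$ with $I(\Phi(|f|))<\infty$. For $\beta\ge1$ we put
\[ \Phi_\beta(t):=t\,\ell(t)^\beta\quad\text{with}\quad \ell(t):=\frac{\ln(t+e^e)}{\ln\ln(t+e^e)}. \]
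The function $\ell$ is non-decreasing and larger than $1$. The notation $\Phi=o(\Phi_\beta)$ refers to $t\to\infty$.

This paper makes two contributions.
\begin{enumerate}
\item We characterize the families that are good for $L^1$. A consistent family is good for $L^1$ if and only if it is a finite union of almost nested families. For $d=1$ this holds if and only if $\Ncal$ is a finite union of chains. Every other family is wide, and then each class $L_\Phi$ with $\Phi=o(\Phi_1)$ contains a function for which the rules diverge almost everywhere; see Theorems~\ref{thm:lower} and~\ref{thm:char}.
\item We show that this gap between $L^1$ and $L\log L/\log\log L$ is exact. More generally, for every real $\beta\ge1$ we give a set $\Ncal_\beta\subset\NN$ that is good for $L_{\Phi_\beta}$ and for no $L_\Phi$ with $\Phi=o(\Phi_\beta)$; see Theorem~\ref{thm:upper}.
\end{enumerate}

The classical general obstruction is due to Rudin \cite{Ru1964}. If $\Ncal$ contains arbitrarily large finite sets in which no element divides the \emph{least common multiple of the others}, then $\Ncal$ is not even good for $L^\infty$. We prove that, for $L^1$, it is enough that no element divides \emph{another one}. In the positive direction, Baker \cite{Ba1976}, Dubins and Pitman \cite{DP1979} and Nair \cite{Na1995} treated sets generated from several chains by least common multiples. In particular, the products of powers of $s$ fixed primes are good for $L\log^{s-1}L$, and the sharpness of this class was settled by Bugeaud and Weber \cite{BW1998} and Karagulyan \cite{Ka2009}. These two papers also treat the set $\Ncal_1$ in \eqref{eq:N1} below, which is good for $L^2$ by \cite{BW1998} and for all $L^p$, $p>1$, by \cite{Ka2009}. We determine its optimal class. To our knowledge, no arithmetic characterization of the good sets was known for any $L^p$. We settle the case $p=1$; for $1<p\le\infty$ the problem remains open.

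The closest analogue of our result is a theorem of Stokolos \cite{St1988} on translation-invariant bases of rectangles in the plane: such a basis either differentiates $L^1$ or requires $L\log L$. In our problem every prime plays the role of a coordinate direction, and the gap turns out to be shorter. In quasi-Monte Carlo integration, nested lattice rules are known as extensible lattice sequences \cite{HHLL2000}, and a strong law for scrambled nets on $L^p$, $p>1$, was proved by Owen and Rudolf \cite{OR2021}.

Our construction bears a resemblance to the randomized trapezoidal rule of Goda, Kazashi and Suzuki \cite{GKS2024}, who build on an idea of Bakhvalov \cite{Ba1961}. They draw the number of nodes at random, so that the divisibility relation which causes aliasing in \eqref{eq:alias} becomes unlikely. In our case the randomness is in the integrand. We multiply trains of bumps that sit on grids with random numbers of nodes, and the randomness ensures that each given rule sees exactly one of the trains.

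Section~\ref{sec:lower} proves the divergence theorem for wide families. Section~\ref{sec:nested} describes all other families and completes the characterization. Section~\ref{sec:upper} shows that the threshold is attained, and Section~\ref{sec:examples} gives examples. Below, $|\cdot|$ denotes both cardinality and Lebesgue measure, and $R^*f:=\sup_{\Lambda\in\Lcal}|R_\Lambda f|$ for the family at hand.

\section{A general divergence theorem}\label{sec:lower}
This section is devoted to the following result, which holds in every dimension and does not require consistency.

\begin{theorem}[Divergence for wide families]\label{thm:lower}
Let $\Lcal$ be wide and let $\Phi=o(\Phi_1)$. Then there is a non-negative $g\in L_\Phi$ such that $\limsup_{\Lambda\in\Lcal}R_\Lambda g(x)=\infty$ for almost every $x$.
\end{theorem}

The main step is to find one function that fools $m$ rules, at the same level and on largely different sets of shifts. The sizes of the rules may be completely different.

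\begin{lemma}[Fooling function with random frequencies]\label{lem:fooling}
Let $L\in\NN$, $m=18L$ and $W=m(4L)^{m+d}$. If $\Lambda_1,\dots,\Lambda_m$ satisfy \eqref{eq:separated}, then there is a trigonometric polynomial $f$ with $0\le f\le L^m$, $I(f)=1$ and
\[ \Bigl|\Bigl\{\max_{1\le i\le m}R_{\Lambda_i}f>\frac L3\Bigr\}\Bigr|\ge\frac12. \]
\end{lemma}

\begin{proof}
We first find $k_j\in\Lambda_j^\perp$, $j=1,\dots,m$, such that for every $i$ and all integers $a_1,\dots,a_m$ of modulus less than $2L$,
\begin{equation}\label{eq:noalias}
a_1k_1+\dots+a_mk_m\in\Lambda_i^\perp\quad\Longrightarrow\quad a_j=0\text{ for all }j\ne i.
\end{equation}
Let $P=\prod_j|\Lambda_j|$, so that $P\ZZ^d\subset\Lambda_j^\perp$ for all $j$. Draw the $k_j$ independently and uniformly from $\Lambda_j^\perp\cap\{1,\dots,P\}^d$.

Fix $i$ and $(a_1,\dots,a_m)$ with $a_j\ne0$ for some $j\ne i$. The class of $k_j$ modulo $\Lambda_i^\perp$ is uniformly distributed on the group
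\[ H=(\Lambda_i^\perp+\Lambda_j^\perp)/\Lambda_i^\perp=(\Lambda_i\cap\Lambda_j)^\perp/\Lambda_i^\perp, \]
whose order is $[\Lambda_i:\Lambda_i\cap\Lambda_j]>W$. Hence the class of $a_jk_j$ is uniformly distributed on $a_jH$. Since $H$ is generated by $d$ elements, we have $|H/a_jH|\le|a_j|^d$, and so $|a_jH|>W/(2L)^d$. Conditioning on the other frequencies, we see that the left side of \eqref{eq:noalias} holds with probability less than $(2L)^d/W$. There are at most $m(4L)^m$ choices of $i$ and $(a_1,\dots,a_m)$. Thus \eqref{eq:noalias} holds with positive probability, and we fix such a choice.

Let $F(t)=\sum_{|a|<L}(1-|a|/L)e^{2\pi iat}$ be the Fej\'er kernel. It satisfies
\[ 0\le F\le L,\qquad \int_0^1F(t)\rd t=1,\qquad \frac{2L}3\le\int_0^1F(t)^2\rd t=\frac{2L^2+1}{3L}\le L. \]
Define
\[ f(x):=\prod_{j=1}^mF(k_j\cdot x). \]
Expanding the product and using \eqref{eq:alias} and \eqref{eq:noalias}, we obtain
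\[ R_{\Lambda_i}f(x)=F(k_i\cdot x),\qquad i=1,\dots,m. \]
By \eqref{eq:noalias} no $k_i$ is zero, so $I(f)=I(R_{\Lambda_1}f)=1$.

It remains to estimate the measure. The polynomial $G:=F\cdot(F-L/3)$ has degree less than $2L$, mean at least $L/3$, and mean square at most $L^3$. Suppose that $ak_i+bk_j=0$ with $i\ne j$ and $|a|,|b|<2L$. Applying \eqref{eq:noalias} once with $i$ and once with $j$ gives $a=b=0$. Therefore the functions $G(k_i\cdot x)$ are pairwise uncorrelated, and Chebyshev's inequality yields
\[ \Bigl|\Bigl\{x\Bigm|\sum_{i=1}^mG(k_i\cdot x)\le0\Bigr\}\Bigr|\le\frac{mL^3}{(mL/3)^2}=\frac12. \]
Outside this set some $G(k_i\cdot x)$ is positive, that is, $F(k_i\cdot x)>L/3$.
\end{proof}

The next lemma assembles fooling functions into a single integrand. We state it for general $\beta$, since it is used again in Section~\ref{sec:upper}.

\begin{lemma}[From fooling functions to divergence]\label{lem:assemble}
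Let $\beta\ge1$ and $A>0$. Suppose that for arbitrarily large $K$ there are a bounded measurable $f\ge0$ and a number $\lambda>0$ with
\[ I(f)=1,\qquad \lambda\,|\{R^*f>\lambda\}|\ge K,\qquad \ell(\|f\|_\infty)^\beta\le AK. \]
Then for every $\Phi=o(\Phi_\beta)$ there is a non-negative $g\in L_\Phi$ with $\limsup_{\Lambda\in\Lcal}R_\Lambda g=\infty$ almost everywhere.
\end{lemma}

\begin{proof}
Let $r\in\NN$. Choose $t_r$ such that $\Phi\le2^{-r}\Phi_\beta$ on $[t_r,\infty)$. Then take $f$ and $\lambda$ as in the assumption, with $K\ge2^r(1+\Phi(t_r))$. Let $B=\{R^*f>\lambda\}$ and $J=\lceil r/|B|\rceil\le2r/|B|$. On average, $J$ independent uniform translates of $B$ leave a set of measure $(1-|B|)^J\le e^{-r}$ uncovered. Fix translations $y_1,\dots,y_J$ that do at least as well, and put
\[ g_r(x):=\frac r\lambda\max_{1\le j\le J}f(x-y_j). \]
The rules are positive and commute with translations, so $R^*g_r>r$ outside a set of measure at most $e^{-r}$. Moreover $I(g_r)\le2r^2/K$, and $\|g_r\|_\infty\le\|f\|_\infty$ because $\lambda\ge K\ge r$. It follows that
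\[ \int_{\{g_r>1\}}\Phi(g_r)\rd x\le\Phi(t_r)I(g_r)+2^{-r}AK\,I(g_r)\le2(1+A)r^22^{-r}. \]

Let $g:=\sup_rg_r$. Since $\sum_rI(g_r)<\infty$, the function $g$ is integrable and $g_r\to0$ almost everywhere. Thus the supremum is attained almost everywhere, and
\[ I(\Phi(g))\le\Phi(1)+\sum_{r\ge1}\int_{\{g_r>1\}}\Phi(g_r)\rd x<\infty. \]
By the Borel--Cantelli lemma, $R^*g=\infty$ almost everywhere. Each $R_\Lambda g$ is finite almost everywhere, so the upper limit is infinite too.
\end{proof}

Theorem~\ref{thm:lower} now follows quickly.
\begin{proof}[Proof of Theorem~\ref{thm:lower}]
As $\Lcal$ is wide, Lemma~\ref{lem:fooling} applies for every $L$. It gives a function $f$ with $\lambda|\{R^*f>\lambda\}|\ge L/6$ for $\lambda=L/3$, and $\ell(\|f\|_\infty)\le\ell(L^{18L})=O(L)$. Apply Lemma~\ref{lem:assemble} with $\beta=1$ and $K=L/6$.
\end{proof}

\begin{remark}
For $d=1$, the frequency $k_j$ is a random multiple of $|\Lambda_j|$, and $F(k_jx)$ has one bump at each node of the trapezoidal rule with $k_j$ nodes. This is where the randomization of \cite{Ba1961} enters; compare \cite{GKS2024}. The function $f$ is a generalized Riesz product. The use of random translates in Lemma~\ref{lem:assemble} is standard and goes back to Calder\'on; see \cite{St1961}.
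\end{remark}

\section{Almost nested lattice rules}\label{sec:nested}
We now show that being wide is the only obstruction to convergence on $L^1$.

\begin{theorem}[Characterization of the strong law]\label{thm:char}
For a consistent family $\Lcal$ of finite subgroups of $\TT^d$, the following are equivalent:
\begin{enumerate}
\item $\Lcal$ is good for $L^1$;
\item $\Lcal$ is good for $L_\Phi$ for some $\Phi=o(\Phi_1)$;
\item $\Lcal$ is not wide;
\item $\Lcal$ is a finite union of almost nested families.
\end{enumerate}
These conditions imply that $\{|\Lambda|\mid\Lambda\in\Lcal\}$ is a finite union of chains. For $d=1$ they are equivalent to this property.
\end{theorem}

We use Dilworth's theorem \cite{Di1950}: a partially ordered set, finite or infinite, without $m$ pairwise incomparable elements is a union of $m-1$ totally ordered sets. Inclusion up to a given index is not a transitive relation, so an extra step is needed.

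\begin{lemma}[Decomposition]\label{lem:decomposition}
A family that is not wide is a finite union of almost nested families.
\end{lemma}

\begin{proof}
Choose $m$ and $W$ such that no $m$ members satisfy \eqref{eq:separated}. List the family as $\Lambda_1,\Lambda_2,\dots$ with non-decreasing orders. Draw an arc $i\to j$ if $i<j$ and $[\Lambda_i:\Lambda_i\cap\Lambda_j]\le W$. If $i<j$ are not joined by an arc, then
\[ [\Lambda_j:\Lambda_i\cap\Lambda_j]\ge[\Lambda_i:\Lambda_i\cap\Lambda_j]>W. \]
Hence among any $m$ vertices two are joined by an arc.

Write $i\prec j$ if a non-empty directed path leads from $i$ to $j$. This is a strict partial order without $m$ pairwise incomparable elements. By Dilworth's theorem, it suffices to show that $\{\Lambda_j\mid j\in X\}$ is almost nested whenever $X$ is totally ordered by $\prec$.

Let $i\prec j$, and take a shortest path from $i$ to $j$. All arcs point forward, so no two non-consecutive vertices of this path are joined. Considering every second vertex, we see that the path has fewer than $2m$ vertices. For any finite subgroups $\Lambda,\Lambda',\Lambda''$ we have
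\begin{align*}
[\Lambda:\Lambda\cap\Lambda'']&\le[\Lambda:\Lambda\cap\Lambda']\,[\Lambda\cap\Lambda':\Lambda\cap\Lambda'\cap\Lambda'']\\
&\le[\Lambda:\Lambda\cap\Lambda']\,[\Lambda':\Lambda'\cap\Lambda''].
\end{align*}
Applying this along the path gives $[\Lambda_i:\Lambda_i\cap\Lambda_j]\le W^{2m}$. With $D:=(W^{2m})!$ we therefore have $D\Lambda_i\subset\Lambda_j$.

For $j\in X$, let $\Gamma_j$ be the sum of the groups $\Lambda_i$ with $i\in X$ and $i\le j$. These finite groups increase with $j$, and $D\Gamma_j\subset\Lambda_j\subset\Gamma_j$. The kernel of multiplication by $D$ on $\TT^d$ has $D^d$ elements. Thus $[\Gamma_j:\Lambda_j]\le D^d$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
Condition (1) is condition (2) with $\Phi(t)=t$. Theorem~\ref{thm:lower} shows that (2) implies (3), and Lemma~\ref{lem:decomposition} shows that (3) implies (4).

Assume (4). If $\Lambda$ has index at most $C$ in $\Gamma$, then $|R_\Lambda f|\le C\,R_\Gamma|f|$. The operator $R_\Gamma$ is the conditional expectation with respect to the $\Gamma$-invariant sets. For $\Gamma_1\subset\Gamma_2\subset\cdots$, the sequence $R_{\Gamma_j}|f|$ is therefore a reversed martingale, and Doob's inequality gives $\lambda|\{\sup_jR_{\Gamma_j}|f|>\lambda\}|\le\|f\|_1$. Summing over the finitely many subfamilies, we get
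\[ \lambda\,|\{R^*f>\lambda\}|\le C'\|f\|_1 \]
with $C'$ independent of $f$ and $\lambda$. By consistency, every trigonometric polynomial $g$ satisfies $R_\Lambda g=I(g)$ for all but finitely many $\Lambda\in\Lcal$. Hence
\begin{equation}\label{eq:density}
\limsup_{\Lambda\in\Lcal}|R_\Lambda f-I(f)|\le R^*(f-g)+\|f-g\|_1.
\end{equation}
Letting $g\to f$ in $L^1$ proves (1).

Finally, split an almost nested family according to the value $c\le C$ of the index in Definition~\ref{def:main}. The orders in each part are of the form $|\Gamma_j|/c$, so they form a chain. Conversely, for $d=1$ a chain of integers corresponds to a nested family of subgroups.
\end{proof}

\begin{remark}
The step from (4) to (1) is Jessen's theorem in its martingale form. By Dilworth's theorem, the result for $d=1$ can also be stated as follows. An infinite set $\Ncal$ is good for $L^1$ if and only if there is an $m$ such that, among any $m$ elements of $\Ncal$, one divides another.
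\end{remark}

\section{Trapezoidal rules attaining the threshold}\label{sec:upper}
From now on $d=1$. Let $q_1<q_2<\cdots$ be the primes, and let
\begin{equation}\label{eq:N1}
\Ncal_1:=\Bigl\{\frac{q_1q_2\cdots q_k}{q_j}\Bigm|1\le j\le k<\infty\Bigr\}.
\end{equation}
Our second main result shows, for $\beta=1$, that the condition $\Phi=o(\Phi_1)$ in Theorems~\ref{thm:lower} and~\ref{thm:char} cannot be weakened to $\Phi=O(\Phi_1)$.

\begin{theorem}[Exact thresholds]\label{thm:upper}
For every real $\beta\ge1$ there is an infinite set $\Ncal_\beta\subset\NN$, given by \eqref{eq:N1} if $\beta=1$, with the following properties:
\begin{enumerate}
\item $\Ncal_\beta$ is good for $L_{\Phi_\beta}$;
\item for every $\Phi=o(\Phi_\beta)$ there is a non-negative $g\in L_\Phi$ with $\limsup_{n\in\Ncal_\beta}R_ng=\infty$ almost everywhere.
\end{enumerate}
\end{theorem}

In this section, constants denoted by $c$, $C$, $C_0,C_1,\dots$ depend only on $\beta$ and on the constant $A$ in Lemma~\ref{lem:criterion}.

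\subsection{Auxiliary results}
We call a function \emph{$n$-invariant} if it has period $1/n$. It is then $n'$-invariant for every divisor $n'$ of $n$. We use repeatedly that $R_nR_{n'}=R_{\lcm(n,n')}$ and that $R_n(uv)=uR_nv$ for $n$-invariant $u$. Put
\[ w_r:=\Bigl(\frac r{\ln(er)}\Bigr)^\beta,\qquad r\in\NN. \]
The first lemma reduces convergence to moment bounds for a dual function.

\begin{lemma}[Convergence criterion]\label{lem:criterion}
Let $\Ncal\subset\NN$ be infinite and let $A>0$. Suppose that for every finite $\Mcal\subset\Ncal$, every non-negative $f\in L^1$ and every $\lambda>0$ there is a function $h\ge0$ with
\begin{equation}\label{eq:dual}
\lambda\Bigl|\Bigl\{\max_{n\in\Mcal}R_nf>\lambda\Bigr\}\Bigr|\le2I(fh)\qquad\text{and}\qquad\|h\|_r\le Aw_r\ \text{ for all }r\in\NN.
\end{equation}
Then $\Ncal$ is good for $L_{\Phi_\beta}$.
\end{lemma}

\begin{proof}
Let $X_1=\{f<2\}$ and $X_r=\{2^{r-1}\le f<2^r\}$ for $r\ge2$. On $X_r$ we have $w_r\le C\ell(f)^\beta$. Distinguishing whether $h\le4Aw_r$ or not, we also have
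\[ fh\le4Aw_rf+2^r(4Aw_r)^{1-r}h^r\qquad\text{on }X_r. \]
The integral of the last term is at most $4Aw_r2^{-r}$, which is summable in $r$. Letting $\Mcal$ exhaust $\Ncal$, we obtain, for $f$ of any sign,
\begin{equation}\label{eq:weak}
\lambda\,|\{R^*f>\lambda\}|\le C\bigl(1+I(\Phi_\beta(|f|))\bigr).
\end{equation}

Let $f\in L_{\Phi_\beta}$ and $K\ge1$. Since $\Phi_\beta(2t)\le C\Phi_\beta(t)$, there is a trigonometric polynomial $g$ with $I(\Phi_\beta(K|f-g|))\le1$: truncate $f$, take Fej\'er means, and use dominated convergence. In particular $\|f-g\|_1\le1/K$. By \eqref{eq:density} and by \eqref{eq:weak} applied to $K(f-g)$, the set where $\limsup_{n\in\Ncal}|R_nf-I(f)|>\lambda+1/K$ has measure at most $2C/(K\lambda)$. Now let $K\to\infty$, and then $\lambda\to0$.
\end{proof}

We obtain $h$ by stopping a sum of conditional probabilities. This device and the product inequality of Lemma~\ref{lem:product} are classical in martingale theory; see for instance \cite{Fr1973}.

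\begin{lemma}[Stopping]\label{lem:stopping}
Let $f\in L^1$ be non-negative and let $\lambda>0$. For $a$ in a finite ordered set, let $M_a\in\NN$, measurable sets $B_a$ and bounded functions $u_a\ge0$ be given. Put $\eta_a:=R_{M_a}\one_{B_a}$. Assume that $M_a$ divides $M_{a'}$ whenever $a'<a$, and that
\begin{equation}\label{eq:witness}
R_{M_a}(fu_a)\ge\lambda\eta_a.
\end{equation}
Then there are $M_a$-invariant functions $\theta_a$ with values in $\{0,1\}$ such that $\sum_a\theta_a\eta_a\le2$ and such that $h:=\sum_a\theta_au_a$ satisfies $\lambda|\bigcup_aB_a|\le2I(fh)$.
\end{lemma}

\begin{proof}
Let $\theta_a$ be the indicator of $\{\sum_{a'<a}\eta_{a'}\le1\}$. It is $M_a$-invariant, and $\sum_a\theta_a\eta_a\le2$ because $\eta_a\le1$. At a point of $\bigcup_aB_a$, either all $\theta_a$ equal $1$, or $\sum_a\theta_a\eta_a>1$. Therefore
\[ \Bigl|\bigcup_aB_a\Bigr|\le\sum_aI(\theta_a\one_{B_a})+\sum_aI(\theta_a\eta_a)=2\sum_aI(\theta_a\eta_a)\le\frac2\lambda I(fh). \qedhere \]
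\end{proof}

\begin{lemma}[Product inequality]\label{lem:product}
Let $N_0\mid N_1\mid\dots\mid N_J$. For $j=1,\dots,J$, let $\xi_j\ge0$ be bounded and $N_{j-1}$-invariant. If $\sum_jR_{N_j}\xi_j\le T$ for a constant $T$, then $I(\prod_j(1+\xi_j))\le e^T$.
\end{lemma}

\begin{proof}
The function $\zeta_j=(1+\xi_j)/(1+R_{N_j}\xi_j)$ is $N_{j-1}$-invariant and satisfies $R_{N_j}\zeta_j=1$. Applying $R_{N_1},\dots,R_{N_J}$ in turn gives $I(\prod_j\zeta_j)=1$. The product of the denominators is at most $e^T$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper} for \texorpdfstring{$\beta=1$}{beta=1}}
Let $N_0=1$ and $N_k=q_1\cdots q_k$. None of the $k$ numbers $N_k/q_j$ divides another, so $\Ncal_1$ is not a finite union of chains. It is thus wide by Theorem~\ref{thm:char}, and assertion (2) follows from Theorem~\ref{thm:lower}.

For assertion (1) we verify \eqref{eq:dual}. It suffices to take $\Mcal=\{N_k/q_j\mid j\le k\le J\}$. For $1\le j\le k\le J$ define
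\[ B_{j,k}:=\{R_{N_k/q_j}f>\lambda\}\setminus\bigcup_{k<k'\le J}\{R_{N_{k'}/q_j}f>\lambda\}. \]
The union of these sets is the level set in \eqref{eq:dual}, and for fixed $j$ they are disjoint. The function $u_{j,k}:=\one_{B_{j,k}}$ is $(N_k/q_j)$-invariant, so
\[ R_{N_k}(fu_{j,k})=R_{N_k}\bigl(u_{j,k}R_{N_k/q_j}f\bigr)\ge\lambda R_{N_k}\one_{B_{j,k}}. \]
Order the pairs $(j,k)$ by decreasing $k$, and apply Lemma~\ref{lem:stopping} with $M_{j,k}=N_k$. This gives the first inequality of \eqref{eq:dual} for
\[ h=\sum_{j=1}^Jh_j,\qquad h_j:=\sum_{k=j}^J\theta_{j,k}u_{j,k}. \]

Each $h_j$ takes values in $\{0,1\}$. It is $N_{j-1}$-invariant, since $N_{j-1}$ divides $N_k/q_j$ for $k\ge j$. As $\lcm(N_j,N_k/q_j)=N_k$, we have
\[ \sum_{j}R_{N_j}h_j=\sum_{j,k}\theta_{j,k}\eta_{j,k}\le2. \]
For $t>0$, Lemma~\ref{lem:product} with $\xi_j=(e^t-1)h_j$ yields $I(e^{th})\le\exp(2e^t)$. Hence $I(h^r)\le r!\,t^{-r}\exp(2e^t)$, and the choice $t=\ln(er)$ gives $\|h\|_r\le e^{2e}r/\ln(er)$. Lemma~\ref{lem:criterion} completes the proof. \qed

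\subsection{Proof of Theorem~\ref{thm:upper} for \texorpdfstring{$\beta>1$}{beta>1}}
Let $\kappa=\lceil\beta\rceil$. We now remove $\kappa$ primes at a time from a product of primes, and select the sets of removed primes at random. Set systems with a prescribed real growth exponent are known from the work of Assouad \cite{As1983}; we prove the version that we need.

\begin{lemma}[Sparse set systems]\label{lem:system}
For all large $s$ there is a family $\Gcal$ of $\kappa$-element subsets of an $s$-element set such that $|\Gcal|\ge cs^\beta$ and every subset $V$ contains at most $C_0|V|^\beta$ members of $\Gcal$.
\end{lemma}

\begin{proof}
If $\beta=\kappa$, take all $\kappa$-element subsets. Otherwise, keep each of them independently with probability $s^{\beta-\kappa}$. By Chebyshev's inequality, $|\Gcal|\ge\kappa^{-\kappa}s^\beta/2$ with probability tending to $1$. Let $C_0=\max\{e^2,1/(\kappa-\beta)\}$. A given set of size $v\ge1$ contains at least $t=\lceil C_0v^\beta\rceil$ members with probability at most
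\[ \Bigl(\frac{ev^\kappa s^{\beta-\kappa}}t\Bigr)^t\le\Bigl(e^{-1}\Bigl(\frac vs\Bigr)^{\kappa-\beta}\Bigr)^{C_0v}\le e^{-C_0v}\Bigl(\frac vs\Bigr)^v. \]
There are at most $(es/v)^v$ such sets, and $\sum_{v\ge1}e^{(1-C_0)v}<1/2$.
\end{proof}

For $b\in\NN$ let $s_b=2^{b+b_0}$, where $b_0$ is a large fixed integer. By the prime number theorem we can choose a set $Q_b$ of $s_b$ primes in $(s_b^2,2s_b^2]$. These sets are disjoint. Let $\Gcal_b$ be a family of subsets of $Q_b$ as in Lemma~\ref{lem:system}. Put $N_0=1$, $N_b=N_{b-1}\prod_{q\in Q_b}q$, and
\[ \Ncal_\beta:=\Bigl\{N_b\Big/\prod_{q\in S}q\Bigm|b\in\NN,\ S\in\Gcal_b\Bigr\}. \]
For fixed $b$ and $V\subset Q_b$, we write $E_V$ for the rule with $N_b/\prod_{q\in V}q$ nodes. Then $E_VE_{V'}=E_{V\cap V'}$ and $E_\emptyset=R_{N_b}$.

\begin{lemma}[Moments within one block]\label{lem:moments}
Fix $b$, and let $g_S\ge0$, $S\in\Gcal_b$, be measurable with $\sum_Sg_S\le1$. Then $u:=\sum_SE_Sg_S$ satisfies
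\[ E_\emptyset(u^r)\le(C_1w_r)^r\,E_\emptyset u\qquad\text{for all }r\in\NN. \]
\end{lemma}

\begin{proof}
Write $\alpha_S=E_Sg_S\in[0,1]$, and expand $u^r$ as the sum of $\alpha_{S_1}\cdots\alpha_{S_r}$ over all $(S_1,\dots,S_r)$. Call an index $i$ \emph{new} if $S_i\not\subset S_1\cup\dots\cup S_{i-1}$. The index $1$ is always new. Fix the set of new indices, say of size $v$. We bound the corresponding part of $E_\emptyset(u^r)$ by summing over $S_r,S_{r-1},\dots,S_1$ in turn.

Let $i\ge2$, fix $S_1,\dots,S_{i-1}$, and let $V$ be their union, so that $|V|\le\kappa v$. Then
\[ E_\emptyset(\alpha_{S_1}\cdots\alpha_{S_{i-1}}\alpha_S)=E_\emptyset\bigl(\alpha_{S_1}\cdots\alpha_{S_{i-1}}E_{S\cap V}g_S\bigr). \]
For each $U\subset V$ we have $\sum_{S:\,S\cap V=U}E_Ug_S\le1$. The sum over $S_i$ therefore contributes a factor bounded by the number of possible sets $S_i\cap V$. This number is at most $C_0(\kappa v)^\beta$ if $i$ is not new. It is at most $(1+\kappa v)^{\kappa-1}$ if $i$ is new. The final sum over $S_1$ gives $E_\emptyset u$. There are fewer than $2^r$ choices for the set of new indices, so with $\delta:=\beta-\kappa+1\in(0,1]$ we get
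\[ E_\emptyset(u^r)\le C^r\Bigl(\max_{1\le v\le r}v^{\beta r-\delta v}\Bigr)E_\emptyset u. \]

Write $v=yr/\ln(er)$, so that $v^{\beta r}=(y^\beta w_r)^r$. If $y\le1$, this is at most $w_r^r$. If $y>1$, then $\ln v\ge\frac12\ln(er)-1$, and hence $v^{-\delta v}\le e^{r-\delta yr/2}$. Since $y^\beta e^{-\delta y/2}$ is bounded, the claim follows.
\end{proof}

To prove assertion (1), we verify \eqref{eq:dual} when $\Mcal$ consists of the blocks $b=1,\dots,J$. Partition $B_b:=\{\max_{S\in\Gcal_b}E_Sf>\lambda\}$ into measurable sets with indicators $g_S$, $S\in\Gcal_b$, such that $E_Sf>\lambda$ wherever $g_S=1$. Let $u_b=\sum_{S\in\Gcal_b}E_Sg_S$. Then $R_{N_b}u_b=R_{N_b}\one_{B_b}=:\eta_b$, and
\[ R_{N_b}(fu_b)=\sum_{S\in\Gcal_b}E_\emptyset(g_SE_Sf)\ge\lambda\eta_b. \]
We apply Lemma~\ref{lem:stopping} with $M_b=N_b$ and the blocks in decreasing order. It gives the first inequality of \eqref{eq:dual} for $h=\sum_b\theta_bu_b$.

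Now fix $r$. Since $\beta>1$, we have for $1\le j\le r$ that
\[ \frac{w_j/j}{w_r/r}\le\Bigl(\frac jr\Bigr)^{\beta-1}\Bigl(1+\ln\frac rj\Bigr)^\beta\le C_2. \]
Let $t=r/(2eC_1C_2w_r)$ and $\xi_b=\theta_b\sum_{j=1}^r(tu_b)^j/j!$. The function $\xi_b$ is $N_{b-1}$-invariant. By Lemma~\ref{lem:moments} and $j!\ge(j/e)^j$,
\[ R_{N_b}\xi_b\le\theta_b\eta_b\sum_{j=1}^r\Bigl(\frac{eC_1tw_j}j\Bigr)^j\le\theta_b\eta_b\sum_{j=1}^r2^{-j}\le\theta_b\eta_b. \]
The multinomial theorem gives $(th)^r/r!\le\prod_b(1+\xi_b)$. Hence Lemma~\ref{lem:product} yields $I(h^r)\le e^2r!\,t^{-r}$, so that $\|h\|_r\le2e^3C_1C_2w_r$. Assertion (1) now follows from Lemma~\ref{lem:criterion}.

For assertion (2), fix $b$ and write $s=s_b$. For $q\in Q_b$, let $\chi_q(x)=1$ if the fractional part of $N_bx/q$ is less than $1/q$, and $\chi_q(x)=0$ otherwise. This function is $(N_b/q)$-invariant. As $N_b/q$ is coprime to $q$, it also satisfies $R_q\chi_q=1/q$. Applying the operators $R_q$ one at a time shows that the $\chi_q$ are independent with means $1/q$. In the same way, $f:=\prod_{q\in Q_b}q\chi_q$ satisfies
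\[ I(f)=1\qquad\text{and}\qquad E_Sf=\prod_{q\in S}q\chi_q. \]
For $S\in\Gcal_b$, consider the set where $\chi_q=1$ exactly for $q\in S$. On it we have $E_Sf>\lambda:=s^{2\kappa}$, and its measure is at least $(2s^2)^{-\kappa}(1-1/s)$. These sets are disjoint, so
\[ \lambda\,|\{R^*f>\lambda\}|\ge2^{-\kappa-1}cs^\beta. \]
On the other hand, $\ell(\|f\|_\infty)\le\ell((2s^2)^s)\le Cs$. Since $s$ can be arbitrarily large, Lemma~\ref{lem:assemble} applies, and the proof of Theorem~\ref{thm:upper} is complete. \qed

\section{Examples}\label{sec:examples}
We close with three examples that illustrate Theorem~\ref{thm:char}.

First, fast growth of the numbers of nodes is of no help by itself. Let $\Ncal$ be the union over $m\in\NN$ of the sets $\{6^{a_m}2^{2jb_m}3^{(m-j)b_m}\mid0\le j\le m\}$, with positive integers $a_m$ and $b_m$. Suitable choices make the ratio of consecutive elements tend to infinity. Among any three elements, one divides the least common multiple of the other two, so Rudin's theorem does not apply. Yet no two elements of the $m$-th set are comparable under divisibility. Hence $\Ncal$ is not good for $L^1$.

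Second, for $d\ge2$ it is not enough that the numbers of nodes form a chain. Let $\Lambda_j\subset\TT^2$ be generated by $2^{-j}(1,z_j)$ with $z_j\in\ZZ$. For $i<j$ we have $|\Lambda_i\cap\Lambda_j|=\gcd(2^i,z_i-z_j)$. Suppose that $(z_j)$ has infinitely many accumulation points in the $2$-adic integers. Choosing large indices near $m$ distinct accumulation points keeps the intersections bounded while the orders grow. The family is therefore wide, and the strong law fails for some integrable function.

Third, for $d\ge2$ the word ``almost'' cannot be omitted from condition (4) of Theorem~\ref{thm:char}. Let $\Lambda_j\subset\TT^2$ be generated by $(3^{-j},0)$ and $(1/2,2^{-j})$. This family is consistent, and $\Lambda_j$ has index $2$ in
\[ \Gamma_j=\bigl((2\cdot3^j)^{-1}\ZZ\times2^{-j}\ZZ\bigr)/\ZZ^2. \]
So the family is almost nested and good for $L^1$. However, $(1/2,2^{-i})\notin\Lambda_j$ for $i<j$, and thus no member contains another.

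\begin{thebibliography}{99}
\bibitem{Fr1973}
D.~Freedman. Another note on the Borel--Cantelli lemma and the strong law, with the Poisson approximation as a by-product. \emph{Ann. Probab.}, 1:910--925, 1973.
\end{thebibliography}

\end{document}
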